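\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vp}{\varphi}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Transcendental Morse inequality]{The strong transcendental Morse inequality on projective manifolds and K\"ahler threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Boucksom, Demailly, P\u{a}un and Peternell conjectured that the volume of any real $(1,1)$-class is at least the integral of $\theta^n$ over the points where a smooth representative $\theta$ has index at most one. We prove this on projective manifolds and on their K\"ahler limits, which include all compact K\"ahler threefolds. The method also determines the minimal volume of a compact complex manifold under a lower bound on the Chern scalar curvature.
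\end{abstract}

\maketitle

\section{Introduction}

In complex geometry, holomorphic sections can often be produced from curvature which is positive only on average. Let $X$ be a compact connected complex manifold of dimension $n$. For a real $(1,1)$-form $\theta$, let $X(\theta,q)$ be the set where $\theta$ is non-degenerate and has exactly $q$ negative eigenvalues, and write
\[
I_q(\theta)=\int_{X(\theta,q)}(-1)^q\theta^n .
\]
If $\theta=\sqrt{-1}F_L$ is the curvature of a Hermitian holomorphic line bundle $L$, then Demailly's holomorphic Morse inequalities \cite{Demailly1985} give
\begin{equation}\label{line-bundle}
I_0(\theta)-I_1(\theta)\leq(2\pi)^n\vol(L)\leq I_0(\theta),
\end{equation}
where $\vol(L)=\limsup_{k\to\infty}n!\,k^{-n}h^0(X,L^k)$. Boucksom \cite{Boucksom2002} extended the volume to the class of any smooth closed real $(1,1)$-form by setting
\[
\vol[\theta]=\sup\Big\{\int_XT_{ac}^n:\ T=\theta+\ddb\psi\geq0\Big\}.
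\]
Here $T_{ac}$ is the absolutely continuous part of the current $T$, and the volume is zero if there is no such $T$.

Boucksom--Demailly--P\u{a}un--Peternell \cite[Conjecture 10.1]{BDPP2013} conjectured that the lower bound in \eqref{line-bundle} does not depend on the presence of a line bundle. Their conjecture has two parts. The strong form asserts that $\vol[\theta]\geq I_0(\theta)-I_1(\theta)$, and that $[\theta]$ contains a K\"ahler current when the right hand side is positive. The weak form, which is a consequence in the K\"ahler case, asserts that
\begin{equation}\label{weak-form}
\vol(\alpha-\beta)\geq\alpha^n-n\,\alpha^{n-1}\cdot\beta
\end{equation}
for nef classes $\alpha,\beta$. Most of the progress concerns the weak form. Building on ideas of Lamari \cite{Lamari1999} and Chiose \cite{Chiose2016}, Xiao \cite{Xiao2015} and Popovici \cite{Popovici2016} proved bigness criteria for $\alpha-\beta$ on K\"ahler manifolds. Witt Nystr\"om \cite{WittNystrom2019} proved \eqref{weak-form} on projective manifolds, and we understand that Tosatti \cite{Tosatti2026} has recently proved it on all compact K\"ahler manifolds.

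Much less is known about the strong form. It holds for real combinations of Chern classes of holomorphic line bundles by \eqref{line-bundle}, and for limits of such classes under deformation, see \cite[Section 10]{BDPP2013}. To our knowledge it has remained open for the other classes, even on projective threefolds. One can approximate $k\theta$ by the curvature of a non-holomorphic line bundle, as in Laeng's thesis \cite{Laeng2002}. But the resulting $\bar\partial$-operator is integrable only up to a negative power of $k$, whereas a change of representative of $[\theta]$ distorts the norms exponentially in $k$.

We say that $X$ \emph{has an algebraic approximation} if it is a fibre $X_0$ of a deformation which has projective fibres $X_{t_i}$ with $t_i\to0$. We prove the following.

\begin{thm}\label{Main-Thm}
Let $X$ be a projective manifold of dimension $n$, or more generally a compact K\"ahler manifold with an algebraic approximation. Then every smooth closed real $(1,1)$-form $\theta$ on $X$ satisfies
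\begin{equation}\label{strong-form}
\vol[\theta]\geq\int_{X(\theta,0)\cup X(\theta,1)}\theta^n .
\end{equation}
If the right hand side is positive, then $[\theta]$ contains a K\"ahler current.
\end{thm}

By Lin's theorem \cite{Lin2017}, every compact K\"ahler threefold has an algebraic approximation. Hence the conjecture holds for all compact K\"ahler threefolds. We do not settle it for arbitrary K\"ahler manifolds of dimension at least four, nor for non-K\"ahler manifolds.

Part of our argument resembles a mechanism used by Chu--Lee \cite{ChuLee2021}, following He--Zeng \cite{HeZeng2019}, for the stability of K\"ahler tori. Through the AM-GM inequality and the maximum principle, a lower bound on the scalar curvature becomes a one-sided pointwise bound on the volume form. Comparing total volumes then identifies the weak limit. In Section~\ref{sec-reg} we prove such a bound for a scalar curvature twisted by $\theta$, and Theorem~\ref{application}(b) compares total volumes in the same way. The regularization in Section~\ref{sec-reg} produces the positive current for us, and reduces \eqref{strong-form} to an inequality between two smooth representatives of $[\theta]$. In Section~\ref{sec-sections} we remove the exponential loss by coupling the non-holomorphic line bundle to $o(k)$ symmetric powers of a fixed vector bundle. This makes the failure of integrability smaller than any exponential on almost all of the relevant sections.

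At the end of the paper we give two further applications of Section~\ref{sec-reg}, valid on every compact complex manifold. That section also yields \eqref{weak-form} on K\"ahler manifolds, see Remark~\ref{rem-weak}. We quote \cite{Tosatti2026} from memory and have not compared it with Section~\ref{sec-reg}, so we claim no priority for \eqref{weak-form} or for any overlap with that work.

\section{Regularization using scalar curvature lower bounds}\label{sec-reg}

In this section $X$ is any compact connected complex manifold. Fix a smooth closed real $(1,1)$-form $\theta$ and a smooth positive volume form $\Omega$. For a smooth Hermitian metric $\omega$, put
\[
\theta_\omega=\theta+\ddb\log\frac{\omega^n}{\Omega},\qquad
\cR_\theta(\omega)=-\tr_\omega\theta_\omega .
\]
When $\theta=-\Ric(\Omega)$, this is the Chern scalar curvature $\cR(\omega)$. Let $\cS$ be the set of all $\omega$ with $\cR_\theta(\omega)\geq-n$. On $X(\theta_\omega,0)$, the AM-GM inequality gives $\theta_\omega^n\leq(\frac1n\tr_\omega\theta_\omega)^n\omega^n$. Hence
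\begin{equation}\label{AMGM}
I_0(\theta_\omega)\leq\int_X\omega^n\quad\text{for all }\omega\in\cS .
\end{equation}

We want to make the right hand side as small as possible. Choose a sequence $g_1,g_2,\dots$ which is $C^\infty$-dense among the Hermitian metrics $g$ with $g^n=\Omega$. The equality case of the AM-GM inequality shows that for every semi-positive $(1,1)$-form $u$ at a point,
\begin{equation}\label{inf-trace}
\inf_j\frac1n\tr_{g_j}u=\Big(\frac{u^n}{\Omega}\Big)^{1/n}.
\end{equation}
This way of writing the Monge--Amp\`ere operator goes back to Gaveau \cite{Gaveau1977}. We regularize by keeping finitely many $g_j$. Let
\[
h_N(t)=e^{t/n}+N^{-1}\min\{t,0\},
\]
and consider the equation
\begin{equation}\label{Bellman}
\min_{j\leq N}\frac1n\tr_{g_j}\big(\theta+\ddb\vp_N\big)=h_N(\vp_N).
\end{equation}

\begin{lma}\label{Bellman-sol}
For each $N$, \eqref{Bellman} has a solution $\vp_N\in C^2(X)$. Moreover,
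\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(a)] $\vp_{N+1}\leq\vp_N$;
\item[(b)] either $\vp_N\to-\infty$ uniformly, or $\vp_N$ converges in $L^1$.
\end{enumerate}
\end{lma}

\begin{proof}
The left hand side of \eqref{Bellman} is a minimum of finitely many uniformly elliptic operators with smooth coefficients. The function $h_N$ is a locally Lipschitz increasing bijection of $\mathbb R$, so large positive and negative constants are super- and subsolutions respectively. Perron's method and the Evans--Krylov theory \cite{CaffarelliCabre1995}, \cite[Chapter 17]{GilbargTrudinger} give a solution in $C^{2,\gamma}$ for some $\gamma>0$.

At a maximum point of $\vp_{N+1}-\vp_N$ we have $\ddb\vp_{N+1}\leq\ddb\vp_N$, and therefore
\[
h_{N+1}(\vp_{N+1})\leq h_N(\vp_N)\leq h_{N+1}(\vp_N).
\]
This proves (a).

To see (b), let $w_N=1+\|\vp_1\|_{L^\infty}-\vp_N\geq1$. Taking $j=1$ in \eqref{Bellman},
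\[
\tr_{g_1}\ddb w_N\leq\tr_{g_1}\theta-nh_N(\vp_N)\leq Cw_N,
\]
with $C$ independent of $N$. The weak Harnack inequality \cite[Theorem 8.18]{GilbargTrudinger}, applied along chains of balls, gives $\int_Xw_N\Omega\leq C\inf_Xw_N$. Together with (a), this implies (b).
\end{proof}

Let $f=\lim_{N}e^{\vp_N}$, a bounded non-negative function. The next lemma shows that $f\Omega$ is the sharp lower bound for the volume forms of metrics in $\cS$.

\begin{lma}\label{volume-form}
The following hold.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(a)] $\omega^n\geq f\Omega$ for every $\omega\in\cS$.
\item[(b)] $\inf_{\omega\in\cS}\int_X\omega^n=\int_Xf\Omega$.
\item[(c)] If $f\not\equiv0$, there is a current $T=\theta+\ddb\vp\geq0$ with $T_{ac}^n\geq f\Omega$ almost everywhere.
\end{enumerate}
\end{lma}

\begin{proof}
We begin with (a). Let $\omega\in\cS$ and $\psi=\log(\omega^n/\Omega)$. The metric $g=e^{-\psi/n}\omega$ satisfies $g^n=\Omega$ and $\tr_g\theta_\omega\leq ne^{\psi/n}$. Given $\delta>0$, by density there is $j$ with $\tr_{g_j}\theta_\omega<ne^{(\psi+\delta)/n}$ on $X$. For large $N$, at a maximum point of $\vp_N-\psi$,
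\[
h_N(\vp_N)\leq\frac1n\tr_{g_j}\theta_\omega<e^{(\psi+\delta)/n}<h_N(\psi+2\delta).
\]
So $\vp_N\leq\psi+2\delta$ on $X$. Letting $N\to\infty$ and $\delta\to0$ gives (a).

\medskip

For (b), fix $N$. At each point, $\tr_{g_j}(\theta+\ddb\vp_N)\leq ne^{\vp_N/n}$ for some $j\leq N$. If $\psi\leq\vp_N+2N^{-1}$ is smooth and sufficiently $C^2$-close to $\vp_N+N^{-1}$, then the open sets
\[
U_j=\big\{\tr_{g_j}(\theta+\ddb\psi)<ne^{\psi/n}\big\},\qquad j\leq N,
\]
cover $X$. Take a subordinate partition of unity $\rho_j$ and define a metric $g$ by $g^{-1}=\sum_j\rho_jg_j^{-1}$. Then $\tr_g(\theta+\ddb\psi)<ne^{\psi/n}$, and $g^n\leq\Omega$ by the concavity of $\log\det$. Hence $\omega=(e^\psi\Omega/g^n)^{1/n}g$ belongs to $\cS$, and
\[
\int_X\omega^n=\int_Xe^\psi\Omega\leq e^{2/N}\int_Xe^{\vp_N}\Omega .
\]
The right hand side tends to $\int_Xf\Omega$. With (a), this proves (b).

\medskip

Finally suppose $f\not\equiv0$. By Lemma~\ref{Bellman-sol}, $\vp_N\to\vp=\log f$ in $L^1$. Put $T=\theta+\ddb\vp$. Passing to the limit in \eqref{Bellman} gives
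\begin{equation}\label{limit-trace}
\tr_{g_j}T\geq nf^{1/n}\quad\text{for all }j
\end{equation}
in the sense of distributions. By density and conformal rescaling, $\tr_gT\geq0$ for every Hermitian metric $g$, so $T\geq0$. Now \eqref{limit-trace} is an inequality of measures, and it therefore holds almost everywhere with $T_{ac}$ in place of $T$. Then (c) follows from \eqref{inf-trace}.
\end{proof}

Combining \eqref{AMGM} with (b) and (c) of Lemma~\ref{volume-form}, we obtain
\begin{equation}\label{reduction}
\inf_{\phi\in C^\infty(X)}I_0(\theta+\ddb\phi)\leq\int_Xf\Omega\leq\vol[\theta].
\end{equation}

\section{Almost holomorphic sections}\label{sec-sections}

In view of \eqref{reduction}, it suffices to bound $I_0(\theta+\ddb\phi)$ from below for each fixed smooth $\phi$. We will do so by counting sections which are almost holomorphic for both weights.

Fix a Hermitian metric $\omega_h$ on $X$, with volume element $dV$. Let $E$ be a smooth Hermitian vector bundle with a unitary connection $\nabla$. We write $D_0$ for $\nabla^{0,1}$ acting on $E$-valued $(0,q)$-forms, and $\Box_q=D_0D_0^*+D_0^*D_0$. This operator is elliptic whether or not $D_0^2=0$. For a bundle $E_k$ indexed by $k$, let $N_q(E_k,\lambda)$ be the number of eigenvalues of $\Box_q$ in $[0,\lambda k]$. Put $c_n=((2\pi)^nn!)^{-1}$.

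We first need Demailly's spectral asymptotics in a form which allows the rank to grow.

\begin{lma}\label{Weyl}
Let $v$ be a smooth real $(1,1)$-form and let $k\to\infty$ along a sequence. Suppose that $E_k$ has rank $r_k$ and that $\sqrt{-1}F_{E_k}-kv\otimes\Id=o(k)$ uniformly in the operator norm. Then
\begin{enumerate}\setlength{\itemsep}{1.5mm}
\item[(a)] $\displaystyle\liminf_{k}\frac{N_q(E_k,\lambda)}{r_kk^n}\geq c_nI_q(v)$ for every $\lambda>0$;
\item[(b)] $\displaystyle\lim_{\lambda\to0}\limsup_{k}\frac{N_q(E_k,\lambda)}{r_kk^n}\leq c_nI_q(v)$.
\end{enumerate}
\end{lma}

\begin{proof}
For $x\in X$, consider the model operator $\Box_q$ on $T_xX$, defined by the constant metric $\omega_h(x)$ and the line bundle of constant curvature $v(x)$. Let $n_x(R,\mu)$ count its Dirichlet eigenvalues in $[0,\mu]$ on the ball of radius $R$, and let $V_R$ be the volume of this ball. We use the constant field case of \cite[Sections 1--3]{Demailly1985}. It says that $n_x(R,\mu)/V_R$ is uniformly bounded for $R\geq1$ and $\mu\leq1$, and that
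\begin{equation}\label{model}
\lim_{\mu\to0}\liminf_{R\to\infty}\frac{n_x(R,\mu)}{V_R}
=\lim_{\mu\to0}\limsup_{R\to\infty}\frac{n_x(R,\mu)}{V_R}
=c_n\mathbf 1_{X(v,q)}\frac{|v^n|}{dV}(x).
\end{equation}

Fix $R>2$ and $\mu\in(0,\frac12)$, and let $B_x=B(x,R/\sqrt k)$. Let $\Pi_x$ be the orthogonal projection onto the span of the Dirichlet eigenforms of $\Box_q$ on $B_x$ with eigenvalue at most $\mu k$, extended by zero. Take holomorphic coordinates centred at $x$ and trivialize $E_k$ by parallel transport along rays. The connection form at $z$ is then $\int_0^1t\,\iota_zF_{E_k}(tz)\,dt$. After dilating by $\sqrt k$, the coefficients of $k^{-1/2}D_0$ and $k^{-1/2}D_0^*$ therefore differ from those of $r_k$ copies of the model by $o(1)$ in the operator norm, uniformly in $x$. G\aa rding's inequality for the model holds for any number of copies with the same constant. So the min-max principle gives, for large $k$ and all $x$,
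\begin{equation}\label{local-count}
r_k\,n_x(R-1,\mu/2)\leq\tr\Pi_x\leq r_k\,n_x(R+1,2\mu).
\end{equation}
Let $d\nu=k^nV_R^{-1}dV$, so that $\nu(B_y)\to1$ uniformly in $y$, and let
\[
J=\int_X\tr\Pi_x\,d\nu(x).
\]
By \eqref{model}, \eqref{local-count} and Fatou's lemma, the upper and lower limits of $J/(r_kk^n)$, taken as $k\to\infty$ and then $R\to\infty$, both tend to $c_nI_q(v)$ as $\mu\to0$. It remains to compare $J$ with $N=N_q(E_k,\lambda)$.

\medskip

For (a), let $\Pi$ be the spectral projection of $\Box_q$ for $[0,\lambda k]$ and let $A=\int_X\Pi_x\,d\nu(x)$. Since $\|\Pi_x\eta\|\leq\|\eta\|_{L^2(B_x)}$, we have $0\leq A\leq1+o(1)$. A unit vector $\eta$ in the range of $\Pi_x$ satisfies $\|\Pi\eta\|^2\geq1-\mu/\lambda$. Hence
\[
(1+o(1))N\geq\tr(\Pi A)\geq(1-\mu/\lambda)J .
\]
Letting $k\to\infty$, $R\to\infty$ and $\mu\to0$ proves (a).

\medskip

For (b), fix $\delta\in(0,1)$. Let $\chi_x$ be the cut-off function which equals $1$ on $B(x,(1-\delta)R/\sqrt k)$, vanishes outside $B_x$, and is affine in the distance to $x$ in between. Write $\cE(\eta)=k^{-1}(\|D_0\eta\|^2+\|D_0^*\eta\|^2)$, and let $\eta_1,\dots,\eta_N$ be orthonormal eigenforms spanning the range of $\Pi$. The spectral theorem on $B_x$ gives
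\[
\sum_{i}\Big(\|\chi_x\eta_i\|^2-\mu^{-1}\cE(\chi_x\eta_i)\Big)
\leq\sum_i\|\Pi_x(\chi_x\eta_i)\|^2\leq\tr\Pi_x .
\]
We integrate in $x$, using $|d\chi_x|\leq\sqrt k/(\delta R)$ and $\cE(\eta_i)\leq\lambda$. This yields
\[
N\Big((1-\delta)^{2n}-\frac{2\lambda+C(\delta R)^{-2}}{\mu}-o(1)\Big)\leq J .
\]
Now let $k\to\infty$, $R\to\infty$, $\lambda\to0$, $\mu\to0$ and $\delta\to0$, in this order.
\end{proof}

For the rest of this section $X$ is projective. This assumption enters only through the following lemma.

\begin{lma}\label{factorization}
There are a holomorphic vector bundle $V$ and a $\bar\partial$-closed $V^*$-valued $(0,1)$-form $\xi$ with the following property. For every $\bar\partial$-closed $(0,2)$-form $\beta$, there are a $(0,1)$-form $\kappa$ and a $\bar\partial$-closed $V$-valued $(0,1)$-form $\zeta$ such that
\[
\beta+\bar\partial\kappa+\xi\wedge\zeta=0 .
\]
\end{lma}

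\begin{proof}
By Serre's vanishing theorem there is a very ample line bundle $H$ with $H^2(X,H)=0$. A basis of its sections gives an exact sequence of vector bundles
\[
0\to\cO\to H^{\oplus(r+1)}\to V\to0 .
\]
The connecting map $H^1(X,V)\to H^2(X,\cO)$ is onto. Up to sign, it is the cup product with the extension class in $H^1(X,V^*)$. Let $\xi$ be a Dolbeault representative of this class.
\end{proof}

We now set up the bundles. Let $\gamma_1,\dots,\gamma_b$ be closed real $2$-forms whose classes form a basis of the image of $2\pi H^2(X,\mathbb Z)$ in $H^2(X,\mathbb R)$, and write $[\theta]=\sum_it_i[\gamma_i]$. By Dirichlet's theorem, for infinitely many $k$ there are integers $p_{i,k}$ with
\[
|p_{i,k}-kt_i|\leq\e_k:=k^{-1/b}\quad\text{for all }i .
\]
We only consider such $k$. As in \cite{Laeng2002}, there is a smooth Hermitian line bundle $L_k$ with a unitary connection of curvature
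\[
\sqrt{-1}F_{L_k}=k\theta+\sum_i(p_{i,k}-kt_i)\gamma_i ,
\]
because the right hand side is closed and has periods in $2\pi\mathbb Z$. Each $\gamma_i^{0,2}$ is $\bar\partial$-closed. Applying Lemma~\ref{factorization} to these $b$ forms and taking linear combinations, we find $\kappa_k$ and $\zeta_k$ with
\begin{equation}\label{defect}
F_{L_k}^{0,2}+\bar\partial\kappa_k+\xi\wedge\zeta_k=0,\qquad
\bar\partial\zeta_k=0,\qquad |\kappa_k|+|\zeta_k|\leq C\e_k .
\end{equation}
Here we have fixed a Hermitian metric on $V$, and from now on $C$ is independent of $k$.

For a local unitary frame $e_1,\dots,e_r$ of $V$, regard the symmetric power $S^jV$ as the homogeneous polynomials of degree $j$ in the $e_a$. Give it the metric for which the monomials $e^I/\sqrt{I!}$ are orthonormal. This metric is independent of the frame, and its Chern curvature has operator norm at most $Cj$. On $S^jV$, multiplication by $e_a$ has norm $\sqrt{j+1}$ and $\partial_a=\partial/\partial e_a$ has norm $\sqrt j$. Put
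\[
m=\big\lfloor k(\log k)^{-1/3}\big\rfloor,\qquad l=\big\lfloor k(\log k)^{-2/3}\big\rfloor,
\]
and
\[
E_k=\bigoplus_{j=0}^mL_k\otimes S^jV,\qquad E_k'=\bigoplus_{j=0}^{m-l}L_k\otimes S^jV ,
\]
with the direct sum metrics and connections. We write $s_j$ for the $j$-th component of a section $s$. The three properties of $m$ and $l$ that we need are
\begin{equation}\label{scales}
\frac mk\to0,\qquad \frac lm\to0,\qquad e^{Ak}\e_k^{\,l}\to0\quad\text{for every fixed }A .
\end{equation}
By the first, $E_k$ and $E_k'$ satisfy the hypothesis of Lemma~\ref{Weyl} with $v=\theta$. By the second, their ranks $r_k=\binom{m+r}{r}$ and $\binom{m-l+r}{r}$ have ratio tending to $1$.

Let $W$ be the operator which multiplies the $j$-th summand of $E_k$ by $\e_k^{-j}$. The next lemma moves the whole failure of integrability into the last summand. Geometrically, we are pulling $L_k$ back to Jouanolou's affine bundle \cite{Jouanolou1973} over $X$, where it becomes holomorphic, and truncating in the fibre degree.

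\begin{lma}\label{operator}
There is an $\operatorname{End}(E_k)$-valued $(0,1)$-form $Z$ such that, pointwise on $X$,
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(a)] $Z$ and $WZW^{-1}$ act on $E_k$-valued forms with operator norm at most $C\sqrt m$;
\item[(b)] $D=D_0+Z$ satisfies $|D^2s|\leq Cm|s_m|$ for every smooth section $s$ of $E_k$.
\end{enumerate}
\end{lma}

\begin{proof}
Write $\xi=\sum_a\xi_a\otimes e_a^*$ and $\zeta_k=\sum_a\zeta_a\otimes e_a$. On forms with values in $\bigoplus_{j\geq0}L_k\otimes S^jV$, consider the globally defined operators
\[
P=\sum_a(\xi_a\wedge)\otimes\partial_a,\qquad Q=\sum_a(\zeta_a\wedge)\otimes e_a .
\]
They lower and raise $j$ by one respectively. The $\partial_a$ commute with each other, so do the $e_a$, and $[\partial_a,e_c]=\delta_{ac}$. Therefore
\[
P^2=Q^2=0,\qquad PQ+QP=\xi\wedge\zeta_k .
\]
Contraction and multiplication are holomorphic bundle maps, and $\xi$ and $\zeta_k$ are $\bar\partial$-closed. Hence $P$ and $Q$ anticommute with $D_0$. They also anticommute with the scalar form $\kappa_k$. By \eqref{defect}, the operator $\hat D=D_0+\kappa_k+P+Q$ satisfies
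\[
\hat D^2=F_{L_k}^{0,2}+\bar\partial\kappa_k+\xi\wedge\zeta_k=0 .
\]

Let $\pi$ be the projection onto $E_k$ and set $Z=\kappa_k+P+\pi Q$. Then
\[
WZW^{-1}=\kappa_k+\e_kP+\e_k^{-1}\pi Q ,
\]
and (a) follows from $|\zeta_k|\leq C\e_k$. For a section $s$ of $E_k$ we have $\hat Ds=Ds+Qs_m$, where the last term lies in the summand $j=m+1$. Applying $\pi\hat D$ gives $0=D^2s+PQs_m$, which proves (b).
\end{proof}

We can now produce the sections. The use of $W$ below is the conjugation argument of Combes--Thomas \cite{CombesThomas1973}, applied in the variable $j$.

\begin{lma}\label{sections}
Fix $\lambda>0$. For large $k$ there is a space $\cH_k$ of smooth sections of $E_k$ such that
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(a)] $\dim\cH_k\geq N_0(E_k',\lambda)-N_1(E_k,3\lambda)$;
\item[(b)] $\|Ds\|\leq k\,\e_k^{\,l}\,\|s\|$ for all $s\in\cH_k$, where $\|\cdot\|$ is the $L^2$ norm.
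\end{enumerate}
\end{lma}

\begin{proof}
Let $\Pi$ be the spectral projection of $\Box_0=D_0^*D_0$ on $E_k$ for $[0,\lambda k]$, and let $G=\Box_0^{-1}(1-\Pi)D_0^*$. Then
\begin{equation}\label{Green}
GD_0=1-\Pi,\qquad \Pi G=0,\qquad \|G\|\leq(\lambda k)^{-1/2}.
\end{equation}
Since $D_0$ preserves each summand, so do $\Pi$ and $G$. In particular $G$ commutes with $W$. By (a) of Lemma~\ref{operator} and $m=o(k)$, both $GZ$ and $WGZW^{-1}$ have norm at most $\frac12$ for large $k$.

Let $\sigma$ be a section of $E_k'$ with $\Pi\sigma=\sigma$. Such sections form a space of dimension $N_0(E_k',\lambda)$. Define
\[
s=(1+GZ)^{-1}\sigma,\qquad \eta=Ds .
\]
As $s=\sigma-GZs$ and $G$ gains one derivative, $s$ is smooth. Moreover $\Pi s=\sigma$, so the map $\sigma\mapsto s$ is injective and $\|\sigma\|\leq\|s\|$.

We first estimate $D_0^*\eta$. By \eqref{Green},
\[
G\eta=(s-\sigma)+GZs=0 .
\]
This means that $D_0^*\eta=\Pi D_0^*\eta$. Since $\|\Pi D_0^*\|=\|D_0\Pi\|\leq\sqrt{\lambda k}$, we get
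\begin{equation}\label{coclosed}
\|D_0^*\eta\|^2\leq\lambda k\|\eta\|^2 .
\end{equation}

Next we estimate $D_0\eta$. We have $Ws=(1+WGZW^{-1})^{-1}W\sigma$, and $\sigma$ has no components with $j>m-l$. Thus
\[
\|s_m\|\leq\e_k^{\,m}\|Ws\|\leq2\e_k^{\,m}\|W\sigma\|\leq2\e_k^{\,l}\|s\| .
\]
Using $D_0\eta=D^2s-Z\eta$ and Lemma~\ref{operator}, we obtain for large $k$
\begin{equation}\label{closed}
\|D_0\eta\|^2\leq Cm^2\e_k^{\,2l}\|s\|^2+\lambda k\|\eta\|^2 .
\end{equation}

Let $\cH_k$ consist of those $s$ for which $\eta$ is orthogonal to all eigenforms of $\Box_1$ with eigenvalue at most $3\lambda k$. This imposes $N_1(E_k,3\lambda)$ linear conditions on $\sigma$, so (a) holds. For $s\in\cH_k$, \eqref{coclosed} and \eqref{closed} give
\[
3\lambda k\|\eta\|^2\leq\|D_0\eta\|^2+\|D_0^*\eta\|^2\leq Cm^2\e_k^{\,2l}\|s\|^2+2\lambda k\|\eta\|^2 .
\]
This implies (b) for large $k$.
\end{proof}

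\section{Proof of Main Theorem}

\begin{proof}[Proof of Theorem~\ref{Main-Thm}]
Fix $\phi\in C^\infty(X)$ and put $v=\theta+\ddb\phi$. We claim that
\begin{equation}\label{smooth-ineq}
I_0(\theta)-I_1(\theta)\leq I_0(v).
\end{equation}

Suppose first that $X$ is projective. Let $E_k^\phi$ be the bundle $E_k$ with its metric multiplied by $e^{-k\phi}$, and denote the new $L^2$ norm by $\|\cdot\|_\phi$. The connection $\nabla-k\partial\phi$ is unitary for this metric and has the same $(0,1)$-part $D_0$. Its curvature satisfies
\[
\sqrt{-1}F_{E_k^\phi}=kv\otimes\Id+o(k),
\]
so Lemma~\ref{Weyl} applies to $E_k^\phi$ with the form $v$.

Fix $\lambda>0$ and let $s\in\cH_k$. The bound on $Z$ in Lemma~\ref{operator} is pointwise, so it is unaffected by the weight. By (b) of Lemma~\ref{sections},
\[
\|D_0s\|_\phi\leq\|Ds\|_\phi+\|Zs\|_\phi
\leq\Big(k\,e^{k\|\phi\|_{L^\infty}}\e_k^{\,l}+C\sqrt m\Big)\|s\|_\phi .
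\]
By \eqref{scales}, the factor in brackets is at most $\sqrt{\lambda k}$ for large $k$. The min-max principle and (a) of Lemma~\ref{sections} then show that
\[
N_0(E_k',\lambda)-N_1(E_k,3\lambda)\leq\dim\cH_k\leq N_0(E_k^\phi,\lambda).
\]
Divide by $r_kk^n$, let $k\to\infty$, and then let $\lambda\to0$. Applying (a) of Lemma~\ref{Weyl} to $N_0(E_k',\lambda)$, and (b) to the other two counting functions, we obtain \eqref{smooth-ineq}.

\medskip

Now suppose that $X=X_0$ is K\"ahler and has an algebraic approximation $X_{t_i}$. After resolving the base of the deformation and passing to a subsequence, we may assume that the base is smooth. The fibres are then given by complex structures $J_t$ on $X$ which depend smoothly on $t$. By Kodaira--Spencer \cite[Theorem 15]{KodairaSpencer1960}, every K\"ahler form on $X_0$ extends to a smooth family of K\"ahler forms on the nearby fibres. Writing $\theta$ as a difference of two K\"ahler forms, we extend it to a smooth family $\theta_t$ of closed $(1,1)$-forms on $X_t$. The projective case gives
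\[
I_0(\theta_{t_i})-I_1(\theta_{t_i})\leq I_0\big(\theta_{t_i}+\sqrt{-1}\partial_{t_i}\bar\partial_{t_i}\phi\big).
\]
The function on Hermitian matrices which equals $|\det|$ on those of index $q$ and vanishes elsewhere is continuous. So we may let $i\to\infty$, and \eqref{smooth-ineq} follows.

\medskip

Taking the infimum over $\phi$ in \eqref{smooth-ineq} and using \eqref{reduction}, we conclude that
\[
\vol[\theta]\geq I_0(\theta)-I_1(\theta),
\]
which is \eqref{strong-form}. Finally, on a compact K\"ahler manifold a class of positive volume contains a K\"ahler current, by Boucksom's theorem \cite{Boucksom2002}.
\end{proof}

The same proof works on any compact K\"ahler manifold for which Lemma~\ref{factorization} holds. This is the case when $H^2(X,\cO)$ is spanned by products of classes in $H^1(X,\cO)$, with $V$ trivial. It therefore covers all blow-ups of complex tori, whether or not they have algebraic approximations.

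The regularization of Section~\ref{sec-reg} has two further consequences which need no K\"ahler assumption. Part (a) below extends a theorem of Demailly \cite{Demailly2011} for projective manifolds. The quantity in (b) was studied by Chen--Xiong--Zhang \cite{ChenXiongZhang2026}, who bounded it from below by the canonical volume and proved equality in special cases, including K\"ahler manifolds with $K_X$ nef. The last assertion is an analogue of the volume convergence in \cite{ChuLee2021}.

\begin{thm}\label{application}
Let $X$ be a compact connected complex manifold of dimension $n$.
\begin{enumerate}\setlength{\itemsep}{1.5mm}
\item[(a)] For every holomorphic line bundle $L$,
\[
(2\pi)^n\vol(L)=\inf_hI_0\big(\sqrt{-1}F_{L,h}\big),
\]
where $h$ ranges over the smooth Hermitian metrics on $L$.
\item[(b)] The infimum of $\int_X\omega^n$ over the Hermitian metrics with Chern scalar curvature $\cR(\omega)\geq-n$ is $(2\pi)^n\vol(K_X)$. Moreover, there is a measure $\mu_X$ with bounded density such that $\omega_i^n\to\mu_X$ in $L^1$ whenever
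\[
\cR(\omega_i)\geq-n-i^{-1}\quad\text{and}\quad\int_X\omega_i^n\to(2\pi)^n\vol(K_X).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $\theta$ be a curvature form of $L$. Popovici \cite{Popovici2008} proved that $\vol[\theta]=(2\pi)^n\vol(L)$ on every compact complex manifold. By the upper bound in \eqref{line-bundle}, both inequalities in \eqref{reduction} are therefore equalities. This proves (a).

Now take $L=K_X$ and $\theta=-\Ric(\Omega)$, so that $\cR_\theta=\cR$. The measure $\mu_X=f\Omega$ has total mass $(2\pi)^n\vol(K_X)$, and the value of the infimum follows from (b) of Lemma~\ref{volume-form}. The metrics $\tilde\omega_i=(1+\frac1{ni})\omega_i$ lie in $\cS$, so $\tilde\omega_i^n\geq\mu_X$ by (a) of the same lemma. Hence
\[
\int_X|\tilde\omega_i^n-\mu_X|=\int_X\tilde\omega_i^n-\int_X\mu_X\to0 ,
\]
and the same holds for $\omega_i$.
\end{proof}

\begin{rem}\label{rem-weak}
For completeness, we explain how \eqref{reduction} gives \eqref{weak-form} on any compact K\"ahler manifold. By the continuity of the volume \cite{Boucksom2002}, we may assume that $\alpha$ and $\beta$ contain K\"ahler forms $A$ and $B$. Let $v=A-B+\ddb\phi$ with $\phi$ smooth, let $\psi$ be the largest $A$-plurisubharmonic function below $\phi$, and put $u=A+\ddb\psi$. Then $\psi\in C^{1,1}$ by \cite{ChuZhou2019,Tosatti2018}. Almost everywhere, $u^n=0$ on $\{\psi<\phi\}$ and $u=v+B$ on $\{\psi=\phi\}$. Where $u>0$, let $b_i$ be the eigenvalues of $B$ with respect to $u$. If $\sum b_i<1$, then $u-B>0$ and $1-\sum b_i\leq\prod(1-b_i)$. It follows that
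\[
u^n-n\,u^{n-1}\wedge B\leq\mathbf 1_{X(v,0)}\,v^n
\]
almost everywhere. Integrating gives $\alpha^n-n\,\alpha^{n-1}\cdot\beta\leq I_0(v)$, and \eqref{reduction} applies.
\end{rem}

\begin{thebibliography}{10}

\bibitem{Boucksom2002} Boucksom, S., {\sl On the volume of a line bundle}, Internat. J. Math. 13 (2002), no. 10, 1043--1063.

\bibitem{BDPP2013} Boucksom, S.; Demailly, J.-P.; P\u{a}un, M.; Peternell, T., {\sl The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), no. 2, 201--248.

\bibitem{CaffarelliCabre1995} Caffarelli, L.; Cabr\'e, X., {\sl Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem{ChenXiongZhang2026} Chen, B.-Y.; Xiong, Y.; Zhang, L., {\sl Scalar curvature, volumes and the Bergman kernel}, preprint, arXiv:2606.01153.

\bibitem{Chiose2016} Chiose, I., {\sl The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016), no. 1, 603--615.

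\bibitem{ChuLee2021} Chu, J.; Lee, M.-C., {\sl K\"ahler tori with almost non-negative scalar curvature}, arXiv preprint, December 2021.

\bibitem{ChuZhou2019} Chu, J.; Zhou, B., {\sl Optimal regularity of plurisubharmonic envelopes on compact Hermitian manifolds}, Sci. China Math. 62 (2019), no. 2, 371--380.

\bibitem{CombesThomas1973} Combes, J.-M.; Thomas, L., {\sl Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973), 251--270.

\bibitem{Demailly1985} Demailly, J.-P., {\sl Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985), no. 4, 189--229.

\bibitem{Demailly2011} Demailly, J.-P., {\sl A converse to the Andreotti-Grauert theorem}, Ann. Fac. Sci. Toulouse Math. (6) 20 (2011), 123--135.

\bibitem{Gaveau1977} Gaveau, B., {\sl M\'ethodes de contr\^ole optimal en analyse complexe. I}, J. Funct. Anal. 25 (1977), no. 4, 391--411.

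\bibitem{GilbargTrudinger} Gilbarg, D.; Trudinger, N. S., {\sl Elliptic partial differential equations of second order}, Classics in Mathematics, Springer, 2001.

\bibitem{HeZeng2019} He, W.; Zeng, Y., {\sl Constant scalar curvature equation and regularity of its weak solution}, Comm. Pure Appl. Math. 72 (2019), no. 2, 422--448.

\bibitem{Jouanolou1973} Jouanolou, J.-P., {\sl Une suite exacte de Mayer-Vietoris en $K$-th\'eorie alg\'ebrique}, Algebraic $K$-theory I, 293--316, Lecture Notes in Math. 341, Springer, 1973.

\bibitem{KodairaSpencer1960} Kodaira, K.; Spencer, D. C., {\sl On deformations of complex analytic structures. III}, Ann. of Math. (2) 71 (1960), 43--76.

\bibitem{Laeng2002} Laeng, L., {\sl Estimations spectrales asymptotiques en g\'eom\'etrie hermitienne}, Ph.D. thesis, Universit\'e de Grenoble I, 2002.

\bibitem{Lamari1999} Lamari, A., {\sl Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999), no. 1, 263--285.

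\bibitem{Lin2017} Lin, H.-Y., {\sl Algebraic approximations of compact K\"ahler threefolds}, arXiv:1710.01083.

\bibitem{Popovici2008} Popovici, D., {\sl Regularization of currents with mass control and singular Morse inequalities}, J. Differential Geom. 80 (2008), no. 2, 281--326.

\bibitem{Popovici2016} Popovici, D., {\sl Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016), 649--655.

\bibitem{Tosatti2018} Tosatti, V., {\sl Regularity of envelopes in K\"ahler classes}, Math. Res. Lett. 25 (2018), no. 1, 281--289.

\bibitem{Tosatti2026} Tosatti, V., preprint on the transcendental Morse inequality on K\"ahler manifolds, 2026 (quoted from memory; not used in the proofs).

\bibitem{WittNystrom2019} Witt Nystr\"om, D., {\sl Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S. Boucksom, J. Amer. Math. Soc. 32 (2019), no. 3, 675--689.

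\bibitem{Xiao2015} Xiao, J., {\sl Weak transcendental holomorphic Morse inequalities on compact K\"ahler manifolds}, Ann. Inst. Fourier 65 (2015), no. 3, 1367--1379.

\end{thebibliography}
\end{document}
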